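\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\to{\longrightarrow}
\def\Spec{\operatorname{Spec}}
\def\Proj{\operatorname{Proj}}
\def\Sing{\operatorname{Sing}}
\def\bsu{{\boldsymbol{u}}}
\def\bsx{{\boldsymbol{x}}}
\def\bsz{{\boldsymbol{z}}}
\def\frakb{\mathfrak{b}}
\def\frakh{\mathfrak{h}}
\def\frakm{\mathfrak{m}}
\def\frakp{\mathfrak{p}}
\def\frakP{\mathfrak{P}}
\def\frakw{\mathfrak{w}}
\def\calE{\mathcal{E}}
\def\calO{\mathcal{O}}
\def\calT{\mathcal{T}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}

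\begin{document}
\title{Dilatations, and resolution of singularities in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $X$ a reduced quasi-excellent Noetherian scheme, of any dimension and characteristic, we construct a blowup, centered in the singular locus, that is normal and regular in codimension three. In particular, each fourfold has a blowup with only finitely many singular points. More generally, we prove that log resolution in dimension $k$ implies log resolution in codimension $k$; this reduces the log resolution problem to isolated singularities.
\end{abstract}
\maketitle

\section{Introduction}

For a reduced quasi-excellent Noetherian scheme $X$, we study how small the singular locus of a blowup of $X$ can be made; see Question~\ref{question:main} below. The motivation is Grothendieck's conjecture~\cite[7.9.6]{EGA} that $X$ has a resolution of singularities. This holds in characteristic zero by Hironaka~\cite{Hironaka} and Temkin~\cite{Temkin}, in dimension two by Lipman~\cite{Lipman}, and in dimension three by Cossart and Piltant~\cite{CP2}. For varieties, de Jong~\cite{deJong} obtains a regular model after a finite extension of the function field. The conjecture is open from dimension four onward; programs aimed at positive characteristic are described in~\cite{Hu, Tian}, and are not used here.

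Normalization provides the Serre conditions $R_1$ and $S_2$, but a normal ring may be far from regular. For instance, Ma, Singh, and Walther~\cite{MSW} answered a question of Dutta by constructing normal local rings $(A,\frakm)$ for which the map from the Koszul cohomology module $H^{\dim A}(\frakm;\,A)$ to the local cohomology module $H^{\dim A}_\frakm(A)$ is zero. One is led to ask how far each of the two Serre conditions can be improved by blowing up. For the conditions $S_k$ there is a complete answer: following Faltings~\cite{Faltings}, Cohen-Macaulay modifications were constructed by Kawasaki~\cite{Kawasaki} and \v Cesnavi\v cius~\cite{Cesnavicius}, and recently MacBrough~\cite{MacBrough} obtained ones that are also normal. The other half of the problem is:

\begin{question}
\label{question:main}
Let $X$ be a reduced quasi-excellent Noetherian scheme, and let $k\ge2$. Is there a projective birational morphism $Y\to X$ such that $Y$ satisfies $R_k$, i.e., such that each local ring of $Y$ of dimension at most $k$ is regular?
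\end{question}

The codimension here is measured on $Y$. Resolving the local rings of $X$ of dimension at most $k$ does not suffice: once the blowups are extended to $X$, new divisors appear over the deeper points, and these carry new singularities of codimension two. As far as we know, the question was open even for $k=2$ and for fourfolds over an algebraically closed field.

We prove that the answer is affirmative for $k\le3$, in a strong form, Theorem~\ref{theorem:three}. Given a nowhere dense closed set $Z$ containing $\Sing X$, there is a normal blowup $Y\to X$ such that, outside a closed subset of $Y$ of codimension at least four, $Y$ is regular and the preimage of~$Z$ is a simple normal crossings divisor. The blowup does not alter the open set where $X$ and~$Z$ already have these properties. For a fourfold, only finitely many bad points remain. For arbitrary $k$, we prove that the corresponding statement is \emph{equivalent} to log resolution in dimension at most $k$, and also to log resolution of isolated singularities of dimension at most $k$, Theorem~\ref{theorem:equivalence}. Thus three cannot be replaced by four without resolving fourfolds.

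Our approach is to contract the bad locus rather than to resolve it. A Noetherian induction, of the kind used in \cite{Temkin, Cesnavicius}, leads to a projective scheme $Y$ over a complete local ring, where only the closed fiber needs repair. The new model need not dominate~$Y$. We resolve a single linear section $G$ of dimension $k$, and show that a sufficiently thin neighborhood of the resolution is regular. The rest of the closed fiber is then contracted to a set of codimension at least $k+1$. The neighborhood is a dilatation in the sense of N\'eron, compare~\cite[\S3.2]{BLR}, and the contraction is modeled on the classical degeneration of a projective variety to the cone over a hyperplane section, see~\cite{Pinkham}.

Definitions and preliminary results are in \S\ref{section:prelim}. The contraction is carried out in \S\ref{section:local}, and globalized in \S\ref{section:global}. In \S\ref{section:three} we treat $k=3$, record consequences for compactifications and integral models, and show that the rings of~\cite{MSW} reappear at the contracted points.

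All schemes below are Noetherian. The \emph{codimension} of a point is the dimension of its local ring, and a property holds \emph{in codimension $k$} if it holds at each point of codimension at most $k$.

\section{Normal crossings, hyperplane sections, and dilatations}
\label{section:prelim}

A \emph{pair} $(X,Z)$ consists of a reduced quasi-excellent scheme $X$ and a nowhere dense closed subset $Z$ that contains $\Sing X$. The pair is \emph{snc} at a point $x$ if $\calO_{X,x}$ is regular, and the radical ideal of $Z$ at $x$ is generated by a product, possibly empty, of distinct members of a regular system of parameters. The snc locus is open and dense, and the snc property is preserved by pullback along regular morphisms.

A blowup $f\colon Y\to X$ is \emph{admissible} if its center is disjoint from the snc locus; in this case $(Y,f^{-1}Z)$ is again a pair. A composition of admissible blowups is an admissible blowup, \cite[Tag~080L]{Stacks}. An admissible blowup is a \emph{resolution in codimension $k$} if $Y$ is normal and $(Y,f^{-1}Z)$ is snc in codimension $k$; it is a \emph{resolution} if $(Y,f^{-1}Z)$ is snc everywhere.

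If $I$ is an ideal sheaf such that $X\smallsetminus V(I)$ is normal and dense, then the normalized blowup of $I$ is the blowup of the integral closure of a suitable power of $I$. Taking for $I$ the ideal of the non-snc locus, one sees that each pair has a normal admissible blowup.

We also use the following consequence of the dimension formula: if $Y$ is integral and projective over a complete local ring, then $\dim\calO_{Y,x}+\dim\overline{\{x\}}=\dim Y$ for each $x\in Y$, and birational schemes of this kind have the same dimension.

The first lemma is a projective form of the local Bertini theorem of Flenner and Trivedi \cite{Flenner, Trivedi}, and is proved by their method.

\begin{lemma}
\label{lemma:bertini}
Let $Y$ be a projective scheme over a complete local ring $(A,\frakm)$, with a very ample line bundle $L$. Given finitely many locally closed subschemes $V$ of $Y$ that are disjoint from the closed fiber, there exists $z\in H^0(Y,L)$ such that, for each $V$ and each $x\in V$, a local equation for $z$ lies outside the square of the maximal ideal of $\calO_{V,x}$.
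\end{lemma}

\begin{proof}
We may replace each $V$ by the members of a stratification. We claim that the strata may be taken of the form $\Spec B$, where $B$ is a domain containing a field, $L$ is trivialized by a global section, and $B$ has derivations $\partial_1,\dots,\partial_e$, with $e\ge\dim B$, such that the vectors
\[
j(s)\colonequals(s,\,\partial_1s,\,\dots,\,\partial_es)\qquad\text{for }s\in H^0(Y,L)
\]
generate $B^{e+1}$. By Noetherian induction, it suffices to arrange this on a dense open subset of a given integral $V=\Spec B$. Let $K$ be the fraction field of $B$. The image of $A$ in $B$ is finite over a subring $A_0=\Lambda[[t_1,\dots,t_g]]$, with $\Lambda$ a field or a Cohen ring. After localizing, $B$ is finite over a polynomial ring $A_0[1/a][w_1,\dots,w_h]$, where $a$ is a multiple of the residue characteristic if $\Lambda$ is not a field. Then $e\colonequals g+h\ge\dim B$.

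If $K$ has characteristic zero, extend the $e$ partial derivatives to $K$. If it has characteristic~$p$, let $K_0$ and $K_1$ be the fraction fields of $A_0[w_1,\dots,w_h]$ and $\Lambda[[t_1^p,\dots,t_g^p]][w_1^p,\dots,w_h^p]$. As $K_0^p\subseteq K_1$, one has $[K^pK_1:K_1]\le[K:K_0]$, so $[K:K^pK_1]\ge[K_0:K_1]=p^e$. Hence $K$ has $e$ linearly independent $K_1$-derivations. In either case, the derivations preserve $B$ once an element is inverted. The sections of $L$ include $1$ and generate the field $K$, so the vectors $j(s)$ span $K^{e+1}$. The claim follows after a further localization.

It now suffices to find $z$ such that $j(z)$ vanishes at no point of any stratum. Suppose first that all strata have the same characteristic. Take any section $s_0$, and sections $s_1,\dots,s_l$ whose vectors generate $B^{e+1}$ on each stratum. Writing $\dim x$ for the dimension of the closure of $x$ in its stratum, one has
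\begin{equation}
\label{equation:rank}
\operatorname{rank}_x\big(j(s_0),\dots,j(s_l)\big)\ \ge\ 1+\min\{l,\,\dim x\}\qquad\text{for each }x.
\end{equation}
Whenever \eqref{equation:rank} holds with $l\ge1$, we show that it holds with $l-1$ in place of $l$ for the sections $s_i+a_is_l$, where $i<l$, and the $a_i\in A$ are suitable elements killed by all the derivations. The case $l=0$ then provides $z$.

The rank drops by at most one, so only the points where it equals $1+\dim x\le l$ need attention. Such a point is a generic point of the closed set where the rank is at most $1+\dim x$; hence there are finitely many. At each of them, take a nontrivial relation $\sum c_ij(s_i)=0$. The span is unchanged provided that $c_l-\sum_{i<l}a_ic_i\neq0$. These finitely many conditions can be met with the $a_i$ in any infinite subset of $A$ that injects into each of the residue fields involved. In characteristic zero, use $\ZZ$. In characteristic $p$, use the powers of $b^p$, where $b\in\frakm$ vanishes at none of the points in question.

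If characteristics $p$ and $0$ both occur, first find a section $s_0$ that works for the strata of characteristic $p$. Then treat the others starting from $s_0,ps_1,\dots,ps_l$. This changes $s_0$ only by a multiple of $p$.
\end{proof}

The next lemma says that a thin neighborhood of a subscheme resembles its normal bundle, however singular the ambient scheme may be along $V(y)$.

\begin{lemma}
\label{lemma:dilatation}
Let $y$ be a nonzerodivisor in a Noetherian ring $B$. Let $\bsz\colonequals z_1,\dots,z_n$ be elements of $B$ that form a regular sequence locally at each prime of $B_y$ containing them. Set $I\colonequals\bsz B_y\cap B$ and $C\colonequals B/I$, and fix $a$ with $y^aI\subseteq\bsz B$. For $N\ge a+2$, set
\[
u_i\colonequals z_i/y^N\qquad\text{and}\qquad T\colonequals B[u_1,\dots,u_n]\ \subseteq\ B_y.
\]
\begin{enumerate}[\,\rm(1)]
\item One has $IT\subseteq y^{N-a}\bsu T$ and $T/\bsu T=C$.
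\item The map $C[U_1,\dots,U_n]/(y^2)\to T/y^2T$ with $U_i\longmapsto u_i$ is an isomorphism.
\item Let $\frakP$ be a prime of $T$ containing $y$, and set $\frakp\colonequals\frakP\cap B$. Suppose $C_\frakp$ is regular, and that elements $\bsx$ of $B$ form part of a regular system of parameters for $C_\frakp$. Then $T_\frakP$ is regular, and $\bsx$, together with those $u_i$ that lie in $\frakP$, is part of a regular system of parameters. If $y$ is a unit multiple of a monomial in $\bsx$ in $C_\frakp$, then the same holds in $T_\frakP$.
\end{enumerate}
\end{lemma}

\begin{proof}
The containment in (1) holds since $y^aI\subseteq y^N\bsu T$. Thus $C$ surjects onto $T/\bsu T$, and this map is injective since its composition with $T/\bsu T\to B_y/\bsz B_y=C_y$ is injective.

The surjection from $C[U_1,\dots,U_n]$ to the associated graded ring of $\bsu T$ becomes bijective when $y$ is inverted. As $y$ is a nonzerodivisor on $C$, it is bijective. Hence $y$ is a nonzerodivisor on each $T/(\bsu T)^m$, i.e., $(\bsu T)^m\cap y^2T=y^2(\bsu T)^m$. The map in (2) is therefore a surjection that induces an isomorphism of associated graded rings, and so it is injective.

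By (2), the prime $\frakP$ corresponds to a prime of $C[U_1,\dots,U_n]$. The two local rings agree modulo the nonzerodivisor $y^2$, so they have the same dimension and the same cotangent space. This proves the first part of (3). If $y$ is a unit multiple of a monomial modulo $IB_\frakp$, then (1) shows that $y(1-yt)$ is a unit multiple of that monomial for some $t\in T_\frakP$.
\end{proof}

When $B$ is local with system of parameters $\bsz,y$, the ideal $I$ lies in the limit closure of $(\bsz,y^N)$, so its elements give classes in the kernel of the map from Koszul to local cohomology, see \cite[\S2]{MSW}. Part (1) says that the dilatation absorbs these elements into $\bsu T$.

Lastly, we recall some facts on toric modifications. Let $t_1,\dots,t_m$ be functions on a regular scheme $\calT$ such that, at each point, the nonunits among them are part of a regular system of parameters. For a rational fan $\Phi$ with support in $\RR^m_{\ge0}$, let $V_\Phi$ be its toric scheme over $\ZZ$, and set $\calT_\Phi\colonequals\calT\times_{\mathbb{A}^m_\ZZ}V_\Phi$. Then $\calT_\Phi$ is log regular; in particular it is normal, and the complement of $V(t_1\cdots t_m)$ is dense, \cite[Theorems~8.2 and~4.1]{Kato}. If each cone of $\Phi$ is \emph{regular}, i.e., generated by part of a basis of $\ZZ^m$, then $\calT_\Phi$ is regular and $V(t_1\cdots t_m)$ supports a simple normal crossings divisor, \cite[\S10]{Kato}, \cite[\S5]{Niziol}.

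\section{Models over a complete local ring}
\label{section:local}

For a scheme $Y$ over a local ring $(A,\frakm)$ with residue field $\kappa$, we write $Y_\kappa$ for the closed fiber. Fix $k\ge1$, and consider the following special case of resolution in dimension $k$:
\begin{itemize}
\item[$(*_k)$] Let $(G,Z)$ be a pair, where $G$ is projective over a complete local ring, $\dim G\le k$, and $G_\kappa\subseteq Z$. If the pair is snc outside $G_\kappa$, then it has a resolution.
\end{itemize}

\begin{theorem}
\label{theorem:local}
Assume $(*_k)$. Let $Y$ be an integral projective scheme of dimension $d$ over a complete local ring $(A,\frakm)$, with an ample line bundle $L$. Suppose $U\colonequals Y\smallsetminus Y_\kappa$ is nonempty and normal, and that $(U,H)$ is a pair that is snc in codimension $k$. Then there is a normal integral projective $A$-scheme $Y^*$, with $Y^*\smallsetminus Y^*_\kappa=U$, such that:
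\begin{enumerate}[\,\rm(1)]
\item There is a closed subset $S$ of $Y^*_\kappa$, empty or of dimension at most $d-k-1$, such that at each point of $Y^*_\kappa\smallsetminus S$ the ideal $\frakm\calO_{Y^*}$ is invertible and the pair $(Y^*,\,H\cup Y^*_\kappa)$ is snc.
\item A positive power of $L|_U$ extends to an ample line bundle on $Y^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Blowing up $\frakm$, we may assume that $\frakm\calO_Y=\calO_Y(-D)$ for a Cartier divisor $D$; we use $y$ for a local equation of $D$. Replacing $L$ by a power of $L(-D)$, assume that $L$ is very ample. If $d\le k$, a resolution of $(Y,\,H\cup Y_\kappa)$ has the required properties, with $S$ empty. So suppose $n\colonequals d-k$ is positive. Pullbacks of $L$ and $D$ are denoted by the same letters.

\smallskip
\emph{Step 1: A linear section.}
Apply Lemma~\ref{lemma:bertini} to the reduced non-snc locus of $(U,H)$, to the snc locus, and to the intersections of components of $H$ within the snc locus. Cut each of these by the section obtained, and repeat. This yields sections $\bsz\colonequals z_1,\dots,z_n$ of $L$. The closure of the non-snc locus has dimension less than $n$, so this locus is disjoint from $V(\bsz)\cap U$. At each point of $V(\bsz)\cap U$, the $z_i$ and the equations of the components of $H$ through the point form part of a regular system of parameters.

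The closure $G$ of $V(\bsz)\cap U$ in $Y$ has dimension at most $k$, so $(G,\,(H\cap G)\cup G_\kappa)$ has a resolution $G'\to G$. Its center is supported in $G_\kappa$. Let $Y_1$ be the blowup of $Y$ along the same center, so that $G'$ is the closure of $V(\bsz)\cap U$ in $Y_1$.

Let $E_1,\dots,E_r$ be the reduced components of $G'_\kappa$. For each component $H_j$ of $H$, let $F_j$ be the closure in $G'$ of the regular, possibly empty, divisor $H_j\cap G$. Two components of $F_j$ cannot meet: by the snc property, their intersection would not be contained in $\bigcup E_\alpha$. Thus the $E_\alpha$ and the $F_j$ are regular divisors whose sum has simple normal crossings.

\smallskip
\emph{Step 2: A polarization.}
Subtracting a small multiple of the exceptional divisor of $G'\to G$ from $L$ gives an ample $\QQ$-divisor on $G'$. Since ampleness is an open condition, there is a $\QQ$-divisor
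\[
\Delta\colonequals\sum_\alpha\frac{p_\alpha}{q_\alpha}E_\alpha
\]
such that $L-\Delta$ is ample, the fractions are positive and in lowest terms, and the $q_\alpha$ are \emph{pairwise coprime}. Choose $e\ge1$ such that $e\Delta$ is integral, $L^e(-e\Delta)$ is globally generated on~$G'$, and $H^0(Y,L^e)\to H^0(G,L^e)$ is surjective. The cokernel of $H^0(G,L^e)\to H^0(G',L^e)$ is killed by $\frakm^{em}$ for some $m$. Replace $\Delta$ by $\Delta+mD$. As $\calO(-D)$ is generated by $\frakm$, the properties above persist, and $L^e(-e\Delta)$ is now generated by sections that come from $Y$.

Let $W\subseteq H^0(Y,L^e)$ be the preimage of $H^0(G',\,L^e(-e\Delta))$, and let $\frakw\subseteq\calO_{Y_1}$ be its base ideal. For $b$ with $bD\ge e\Delta$ on $G'$, one has
\begin{equation}
\label{equation:base}
\frakm^bH^0(Y,L^e)\subseteq W,\qquad y^b\in\frakw,\qquad\text{and}\qquad\frakw\calO_{G'}=\calO_{G'}(-e\Delta).
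\end{equation}

\smallskip
\emph{Step 3: A thin neighborhood.}
For $N\ge1$, let $\calT$ be the affine $Y_1$-scheme obtained by adjoining the local fractions $u_i\colonequals z_i/y^N$; it agrees with $Y_1$ over $U$. Let $\calE_\alpha$ be the reduced preimage of $E_\alpha$ in $\calT$. We claim that the following hold for $N\gg0$:
\begin{enumerate}[\,\rm(a)]
\item Near $\calT_\kappa$, the scheme $\calT$ is regular, and the $\calE_\alpha$, the $V(u_i)$, and the closures of the $H_j$ are regular divisors, possibly empty, whose sum has simple normal crossings.
\item One has $\frakw\calO_\calT=\calO_\calT\big(-\sum (ep_\alpha/q_\alpha)\calE_\alpha\big)$.
\item The map $\calT_\kappa\to Y_1$ factors through $G'$, and the restriction of the line bundle $\frakw\calO_\calT$ to $\calT_\kappa$ is the pullback of $\calO_{G'}(-e\Delta)$.
\end{enumerate}

Cover $Y_1$ by finitely many affine open sets $\Spec B$ on which $L$ and $D$ are trivialized, and on which $E_\alpha$ and $F_j$ are cut out in $G'$ by elements $x_\alpha$ and $h_j$ of $B$. We use the notation of Lemma~\ref{lemma:dilatation}; thus $I$ is the ideal of $G'$. Since $IT\subseteq yT$, the first part of (c) holds. Let $\frakP$ be a prime of $T$ containing $y$. By the lemma, $T_\frakP$ is regular, the nonunits among the $x_\alpha$, $h_j$, and~$u_i$ are part of a regular system of parameters, and $y$ is a unit multiple of a monomial in the $x_\alpha$, with positive exponents. In particular, $x_\alpha$ is a local equation for $\calE_\alpha$.

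To finish (a), let $\frakh\subseteq B$ be the ideal of the closure of $H_j$. As $H_j$ and $G$ are transversal, one has $\frakh+I=(h_j)+I$ and $\frakh\cap I=\frakh I$ after inverting $y$. Hence there exist $g\in\frakh B_y$ and an integer~$c$, both independent of $N$, with
\[
g-h_j\in y^{-c}I\qquad\text{and}\qquad y^c\frakh\ \subseteq\ gB+\frakh I.
\]
For $N\ge a+c+2$, it follows that $g-h_j\in y^2T$ and $y^c\frakh T\subseteq gT+y^{c+1}\frakh T$. By Nakayama's lemma, $y^c\frakh T_\frakP\subseteq gT_\frakP$, so $g$ and $\frakh$ generate the same ideal of $T_\frakP[1/y]$. Moreover, $g$ is either a unit at $\frakP$, or may replace $h_j$ among the regular parameters. Therefore $g$ is a local equation for the closure of $H_j$, which proves (a).

Set $\xi\colonequals\prod x_\alpha^{ep_\alpha/q_\alpha}$. By~\eqref{equation:base} one has $\frakw+I=\xi B+I$, and $IT\subseteq y\frakw T$ for $N>a+b$. Hence $\frakw T=\xi T+y\frakw T$, and (b) follows by Nakayama's lemma. The map $\frakw\to\frakw T/y\frakw T$ kills $\frakw\cap I$, so it induces a surjection $\frakw C\otimes_CT/yT\to\frakw T/y\frakw T$. These maps glue to a surjection of line bundles, which proves (c). We now fix such an $N$.

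\smallskip
\emph{Step 4: The contraction.}
Let $w_1,\dots,w_s$ generate the $A$-module $\frakm^{eN}W$. By~\eqref{equation:base}, this module has finite colength in $H^0(Y,L^e)$, so
\[
(z_1^e:\dots:z_n^e:w_1:\dots:w_s)\colon\ U\to\PP_A^{n+s-1}
\]
is a closed immersion over the punctured spectrum of $A$. Let $Y_2$ be the normalization of the closure of the image; then $Y_2\smallsetminus(Y_2)_\kappa=U$. Let $S\subseteq Y_2$ be the locus where the last $s$ coordinates vanish. It lies in the closed fiber and, with its reduced structure, is finite over~$\PP_\kappa^{n-1}$. Hence $\dim S\le d-k-1$.

Let $\calT'$ be the normalization of the affine $\calT$-scheme obtained by adjoining the $u_i^e/\xi$, where $\xi$ is a local generator of $\frakw\calO_\calT$. We claim that $Y_2\smallsetminus S\cong\calT'$.

Let $Y_3$ be the normalized blowup of $Y_1$ along the base ideal
\[
\frakb\colonequals(z_1^e,\dots,z_n^e)+y^{eN}\frakw,
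\]
and let $\pi\colon Y_3\to Y_2$ be the resulting proper birational morphism. Then $\pi^{-1}(Y_2\smallsetminus S)$ is the open set where $\frakb\calO_{Y_3}=y^{eN}\frakw\calO_{Y_3}$. On this set $u_i^e\in\frakw\calO_{Y_3}$, so the $u_i$ are regular by normality; hence it maps to $\calT$, and then to $\calT'$. Conversely, $\frakb\calO_{\calT'}=y^{eN}\frakw\calO_{\calT'}$ is invertible, which gives an inverse map. Thus $\pi^{-1}(Y_2\smallsetminus S)=\calT'$.

Suppose $\Gamma\subseteq\calT'_\kappa$ is an integral curve that is proper over $\kappa$. Since $\calT'$ is affine over $Y_1$, the map $\Gamma\to G'$ provided by (c) is finite. By (c), the restriction of $\pi^*\calO(1)$ to $\Gamma$ is the pullback of the ample line bundle $L^e(-e\Delta-eND)$. Hence $\pi$ does not contract $\Gamma$. It follows that the proper birational morphism $\calT'\to Y_2\smallsetminus S$ is finite. As $Y_2$ is normal, the claim follows.

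\smallskip
\emph{Step 5: The remaining toric singularities.}
Let $\varepsilon_1,\dots,\varepsilon_r,f_1,\dots,f_n$ be the basis of $\ZZ^{r+n}$ corresponding to the $x_\alpha$ and the $u_i$. Let $\sigma$ be the simplicial cone generated by $f_1,\dots,f_n$ and
\[
\rho_\alpha\colonequals q_\alpha\varepsilon_\alpha+p_\alpha(f_1+\dots+f_n)\qquad\text{for }1\le\alpha\le r.
\]
The dual cone is generated by the exponents of the $x_\alpha$ and the $u_i^e/\xi$. So, by (a) and (b), one has $\calT'=\calT_\sigma$ locally over a neighborhood of $\calT_\kappa$.

The facet of $\sigma$ that omits $f_i$ is regular. Indeed, modulo the other $f_j$, its generators become the vectors $q_\alpha\varepsilon_\alpha+p_\alpha f_i$. These are linearly independent modulo each prime integer, since the prime divides at most one $q_\alpha$, and then does not divide $p_\alpha$. (This is the familiar smoothness criterion for Seifert bundles, see~\cite{Kollar}.) Hence a face of $\sigma$ that is not regular contains every~$f_i$, and also some $\rho_\alpha$.

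By \cite[Theorem~11.1.9]{CLS}, a sequence of star subdivisions turns $\sigma$ into a regular fan $\Phi$ that contains each regular face of $\sigma$. At each step, the negative of the new divisor is relatively ample. Hence $V_\Phi\to V_\sigma$ is the blowup of a monomial ideal whose zero set lies in the orbits of the nonregular faces. A monomial ideal is unaffected by rescaling the $x_\alpha$ and $u_i$ by units, so we obtain an ideal sheaf on $\calT'=Y_2\smallsetminus S$. Its zero set lies in the closed fiber, and in the locus where all the $u_i^e/\xi$ vanish. The latter locus is defined by the first $n$ coordinates on $Y_2$, so it is closed in $Y_2$ and disjoint from $S$. Thus the ideal sheaf extends to $Y_2$ by the unit ideal.

Let $Y^*$ be its blowup, and identify $S$ with its preimage. Near its closed fiber, $Y^*\smallsetminus S$ is locally $\calT_\Phi$. Apply the facts recalled at the end of \S\ref{section:prelim} to all the divisors in (a), using the product of $\Phi$ with an orthant. This shows that $Y^*$ is normal and satisfies (1). The center of $Y^*\to Y_2$ is disjoint from $U$, and the ample line bundle $\calO_{Y_2}(1)$ restricts to $L^e$ on $U$, so (2) holds as well.
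\end{proof}

\section{Resolution in dimension \texorpdfstring{$k$}{k} and in codimension \texorpdfstring{$k$}{k}}
\label{section:global}

The models of the preceding section can be patched into a blowup of an arbitrary pair:

\begin{theorem}
\label{theorem:equivalence}
For each integer $k\ge1$, the following are equivalent:
\begin{enumerate}[\,\rm(1)]
\item Each pair, of any dimension, has a resolution in codimension $k$.
\item Each pair of dimension at most $k$ has a resolution.
\item Each pair $(\Spec R,\,Z)$, with $R$ a normal local ring of dimension at most $k$, that is snc on the punctured spectrum has a resolution.
\item Condition $(*_k)$ holds.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2), and (2) implies both (3) and (4).

Assume (4), and let $(X,Z)$ be a pair. Passing to a normal admissible blowup and then to its components, we may assume that $X$ is normal and integral. For a normal admissible blowup $f\colon Y\to X$, consider those generic points of the non-snc locus of $(Y,f^{-1}Z)$ that have codimension at most $k$. They are finite in number; let $\Sigma(Y)$ be the closure of their images in $X$. Over $X\smallsetminus\Sigma(Y)$, the pair $(Y,f^{-1}Z)$ is snc in codimension $k$. Choose $Y$ such that $\Sigma(Y)$ is minimal, and let $I$ be the ideal of its center. To prove (1), we show that $\Sigma(Y)$ is empty.

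If not, let $x$ be a generic point of $\Sigma(Y)$. Then $(X,Z)$ is not snc at $x$, so $x$ lies in $Z$ and has codimension at least two. Let $(A,\frakm)$ be the completion of $\calO_{X,x}$. As $\calO_{X,x}\to A$ is regular, $A$ is a normal domain, and the blowup $Y\times_X\Spec A$ of $IA$ is normal. Let $U$ be the complement of its closed fiber, and $H$ the preimage of $Z$ in $U$. No proper generization of $x$ lies in $\Sigma(Y)$, so $(U,H)$ is snc in codimension $k$.

Theorem~\ref{theorem:local} provides a model $Y^*$ of $U$, and a very ample line bundle $M$ on $Y^*$ with $M|_U\cong I^m\calO_U$. Replacing $M$ by a power, assume that $f_*(I^m\calO_Y)=I^m$. Then
\[
I^*\colonequals H^0(Y^*,M)\ \subseteq\ H^0(U,\calO_U)\ =\ A
\]
is an ideal whose blowup is $Y^*$, and that agrees with $I^mA$ on the punctured spectrum. For $c\gg0$, the ideal $I^*$ contains $\frakm^cI^mA$, with a quotient of finite length. Hence $I^*$ is extended from an ideal $J$ of $\calO_{X,x}$. Let $I'$ be the intersection of the preimage of $J$ in $\calO_X$ with the saturation of $I^m$ along $\overline{\{x\}}$. Then $I'_x=J$, and $I'$ agrees with $I^m$ outside $\overline{\{x\}}$. The normalized blowup $Y'$ of $I'$ is thus admissible, agrees with $Y$ outside $\overline{\{x\}}$, and satisfies $Y'\times_X\Spec A=Y^*$.

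Let $Z'$ be the preimage of $Z$ in $Y'$. We claim that $(Y',Z')$ is snc at each point $v$ over $x$ of codimension at most $k$. Regarded as a point of $Y^*_\kappa$, the point $v$ has the same codimension, so it is not in $S$. The map $\calO_{Y',v}\to\calO_{Y^*,v}$ is regular, and induces an isomorphism of completions. Hence $\calO_{Y',v}$ is regular, $Z'$ is a divisor at $v$, and its reduced equation factors in $\calO_{Y^*,v}$ as a product of distinct regular parameters. It remains to check that the equation $g$ of a component of $Z'$ has only one such factor. If the component lies over $x$, this holds since $\calO_{Y^*,v}/(g)=\calO_{Y',v}/(g)$ is a domain. Otherwise, by flatness, no factor of $g$ defines a component of the divisor $Y^*_\kappa$. Two factors of $g$ would then generate a prime corresponding to a point of $U$, at which $V(g)$ is singular. But the image of this point in $Y'$ has codimension at most $k$ and lies over $X\smallsetminus\Sigma(Y)$, so $V(g)$ is regular there, and remains so after a regular base change. This proves the claim.

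It follows that $\Sigma(Y')$ is the closure of finitely many points of $\Sigma(Y)\smallsetminus\{x\}$. As $x$ is a generic point of $\Sigma(Y)$, this contradicts minimality. Thus (4) implies (1).

Finally, we show by induction on $k$ that (3) implies (2). A pair of dimension at most $k$ has a resolution in codimension $k-1$; for $k=1$, any normal admissible blowup will do. The non-snc locus of the resulting pair is a finite set of closed points. At each of these, (3) provides a resolution whose center is supported at the point. Blowing up these centers resolves the pair.
\end{proof}

\section{Resolution in codimension three}
\label{section:three}

We use the following results, where $G$ is a reduced separated excellent scheme of dimension at most three.
\begin{enumerate}[\,\rm(A)]
\item There is a proper birational morphism from a regular scheme to $G$ that is an isomorphism over the regular locus, \cite[Theorem~1.1]{CP2}.
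\item If $G$ is regular, an ideal sheaf $J$ with nowhere dense zero set becomes invertible after a sequence of blowups with regular centers lying over $V(J)$, see \cite[Proposition~4.4]{CP1} and \cite[\S4]{CP2}.
\item If $G$ is regular and $Z$ is a reduced divisor, the preimage of $Z$ becomes a simple normal crossings divisor after a sequence of blowups with regular centers, each of which is contained in the strict transform of $Z$ and lies over $\Sing Z$, \cite[Theorem~1.4]{CJS}.
\end{enumerate}

The morphism in (A) may be taken to be a blowup with center in $\Sing G$; compare~\cite{KW}. Indeed, given $\widetilde G\to G$ as in (A), there is an ideal $J$, with $V(J)\subseteq\Sing G$, whose blowup $G_1$ dominates $\widetilde G$, \cite[Tag~081T]{Stacks}. Applying (B) to $J\calO_{\widetilde G}$ gives a regular blowup $G_2\to\widetilde G$, with center over $\Sing G$, that factors through $G_1$. Then $G_2$ is also the blowup of $G_1$ along the preimage of that center, so $G_2\to G$ has the required form.

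\begin{theorem}
\label{theorem:three}
Let $X$ be a reduced quasi-excellent Noetherian scheme, and $Z$ a nowhere dense closed subset containing $\Sing X$. Then there is a blowup $f\colon Y\to X$, with center disjoint from the snc locus of $(X,Z)$, such that $Y$ is normal and $(Y,f^{-1}Z)$ is snc in codimension three. In particular, $X$ has a blowup with center in $\Sing X$ that is normal and satisfies $R_3$.
\end{theorem}

\begin{proof}
By Theorem~\ref{theorem:equivalence}, it suffices to verify $(*_3)$. Let $(G,Z)$ be as in that condition, and set $U\colonequals G\smallsetminus G_\kappa$. After a blowup, $G_\kappa$ is a Cartier divisor, with local equation $y$. The only difficulty is that (C) would blow up the crossings of $Z\cap U$. Let $Q$ be the set of these crossings. The local rings of $U$ have dimension at most two, so $Q$ is finite, and the closure of each $P\in Q$ is a curve that is finite over the complete local base; it thus has a unique closed point. Blowing up closed points, assume that these curves are disjoint.

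We first make the pair snc along $\overline Q$. Fix $P\in Q$, with closed point $q$ in its closure. Take functions $z_1,z_2$ near $q$ that define the two branches of $Z$ at $P$. Let $V\subseteq U$ be an open neighborhood of $P$ on which $V(z_1,z_2)=\{P\}$ and $V(z_1z_2)=Z\cap V$. Blow up the scheme-theoretic intersection of $\overline{\{P\}}$ and $G\smallsetminus V$, which is supported at $q$; this separates their strict transforms. Then blow up closed points over $q$ until $\overline{\{P\}}$ is regular. Now $\overline{\{P\}}$ has an affine neighborhood in which each point lies in $V$ or over $q$. On this neighborhood, Lemma~\ref{lemma:dilatation} shows that blowing up $(z_1,z_2,y^N)$, for $N\gg0$, makes the pair snc along the closure of $P$: the preimage of $Z$ is defined there by $xu_1u_2$, where $x$ lifts a uniformizer of the curve. Extend this blowup by taking the closure of its center. All these centers lie over $q$, so the points of~$Q$ may be treated one at a time.

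Next, a blowup with center in $\Sing G$ makes $G$ regular, and does not alter $U$ or a neighborhood of $\overline Q$. The set $Z$ is now a divisor. Apply (C) on $G\smallsetminus\overline Q$, where $\Sing Z$ lies in the closed fiber. We may take the centers to be irreducible; extend each blowup by taking the closure of its center. It remains to check that, at each stage, the pair is still snc over some neighborhood $\Omega$ of $\overline Q$ in $G$.

If a center lies over a closed point of $G$, remove that point from $\Omega$. Any other center is a curve. Its generic point lies on the strict transform of $Z$ and over $\Sing Z$, so it is a singular point of the reduced total transform of $Z$: either it also lies on an exceptional divisor, or the map to $G$ is a local isomorphism there. Over $\Omega$, the closure of the center is therefore empty, or a component of the intersection of two components of a simple normal crossings divisor. Blowing it up preserves the snc property.
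\end{proof}

\begin{corollary}
\label{corollary:applications}
The following hold in every characteristic.
\begin{enumerate}[\,\rm(1)]
\item A reduced quasi-excellent Noetherian scheme of dimension four has a normal blowup, with center in the singular locus, that has only finitely many singular points.
\item Let $U$ be a regular scheme that is separated and of finite type over a quasi-excellent Noetherian scheme. Then $U$ has a normal compactification $Y$ such that $(Y,\,Y\smallsetminus U)$ is snc in codimension three. If $U$ is quasi-projective, $Y$ may be taken projective.
\item A smooth projective variety over a number field has a normal flat projective model over the ring of integers that, outside a closed subset of codimension at least four, is regular with closed fibers supported on simple normal crossings divisors. For a threefold, this closed subset is finite.
\end{enumerate}
\end{corollary}

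\begin{proof}
In a scheme of dimension four, a closed set all of whose points have codimension four is finite; this gives (1). For (2), apply Theorem~\ref{theorem:three} to a reduced compactification in which $U$ is dense, with $Z$ the boundary. For (3), apply it to a flat projective model, with $Z$ the union of the fibers that are not smooth.
\end{proof}

We end by examining the singularity that is left at the set $S$ in Theorem~\ref{theorem:local}, in a case where everything is explicit.

\begin{example}
\label{example:segre}
Let $\kappa$ be an algebraically closed field, and let $R$ be the Segre product of the homogeneous coordinate rings of a smooth plane cubic and of $\PP^2$. By \cite[Theorem~3.2]{MSW}, the ring $R$ is normal of dimension four, is not Cohen-Macaulay, and the natural map $H^4(\frakm_R;\,R)\to H^4_{\frakm_R}(R)$ is zero.

Take $A\colonequals\kappa[[t]]$ and $Y\colonequals\Proj(R\otimes_\kappa A)$, with $H$ empty and $k=3$. Let $z\in R_1$ define a smooth hyperplane section. Then one may take $G'=G$, $\Delta=D|_G$, and $e=1$, so that $W=Az+tAR_1$. Before normalization, the chart of $Y_2$ where the first coordinate is nonzero has coordinate ring
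\[
A\big[t^{N+1}R_1/z\big]\ \cong\ (R\otimes_\kappa A)/(z-t^{N+1}).
\]
This ring satisfies $S_2$ and has a single singular point, so it is normal, and that point is $S$. The completed local ring at $S$ is $R'\colonequals\widehat R[t]/(z-t^{N+1})$, which is free over $\widehat R$.

Let $\bsx$ be a basis of $R_1$ that includes $z$. The natural map $H^4(\bsx,t;\,R')\to H^4_{\frakm_{R'}}(R')$ factors through $H^4(\bsx;\,R')$, and is therefore zero. Omitting the redundant generator $z$ does not change the image, as $z$ annihilates the Koszul cohomology on the other generators. Thus $R'$ is a normal ring with an isolated singularity for which $H^4(\frakm_{R'};\,R')\to H^4_{\frakm_{R'}}(R')$ is zero.
\end{example}

The contraction may thus create points that are not Cohen-Macaulay, and our method does not combine the two halves of the problem discussed in the introduction:

\begin{question}
Does each reduced quasi-excellent Noetherian scheme have a projective birational modification that is both Cohen-Macaulay and regular in codimension three?
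\end{question}

\end{document}
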